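\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\setlist[enumerate]{label=\textup{(\roman*)}}
\newcommand{\F}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\CC}{\mathscr C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fd}{\mathfrak d}
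\newcommand{\fa}{\mathfrak a}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[$2$-Selmer groups of twists of an arbitrary abelian variety]{On $2$-Selmer groups of quadratic twists of an arbitrary abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety over a number field $F$. We prove that, as $A_d$ runs over the quadratic twists of $A$, the dimension of the $2$-Selmer group of $A_d$, less an explicit local term, has a limiting distribution. Nothing is assumed about the $2$-torsion, isogenies, endomorphisms or polarisations of $A$, and the result holds jointly for any finite collection of abelian varieties.

We show also that, for any finite Galois extension $K/F$, the twists for which $\Sel^2(A_d/K)$ is a prescribed Galois module have a natural density. Further, we give criteria for the Selmer rank to obey an exact formula for $100\%$ of twists, and for the Selmer ranks of two families to be conditionally independent. The usual moments do not determine these distributions, so we supplement them with averages of Hermitian Gauss sums.
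\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $A$ be an abelian variety over a number field $F$, with quadratic twists
\[\{A_d~:~d\in F^\times/F^{\times2}\}.\]
We order these by the norm of the discriminant of $F(\sqrt d)/F$. When $F=\QQ$, all our results hold equally for squarefree $d$ ordered by $|d|$. We study the groups $\Sel^2(A_d/F)$ under no assumption on $A$. Since $A$ may be a Weil restriction, this includes the Selmer groups of twists after any finite extension of $F$. Our starting point is the work of Morgan--Paterson \cite{MP}, which treats elliptic curves over $\QQ$ with full $2$-torsion after a quadratic extension.

\subsection{A limit law for $2$-Selmer}

\begin{notation}\label{not:g}
For a Galois submodule $B\subseteq A[2]$, put
\[t_B(d)=\sum_p\big(\dim (A/B)(F_p)[2]-\dim A(F_p)[2]\big),\]
the sum being over the odd primes of good reduction which ramify in $F(\sqrt d)$. Put
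\[g_A(d)=\max_B t_B(d),\qquad e_A(d)=\dim\Sel^2(A_d/F)-g_A(d).\]
\end{notation}

\begin{theorem}\label{intro:law}
Let $A^{(1)},\dots,A^{(l)}$ be abelian varieties over $F$. There is a probability measure $\mu$ on $\ZZ^l$ such that, for every $r\in\ZZ^l$, the set
\[\{d~:~e_{A^{(j)}}(d)=r_j\textup{ for }j=1,\dots,l\}\]
has natural density $\mu(r)$.
\end{theorem}

Limit laws for $2$-Selmer ranks go back to Heath-Brown \cite{HB} and Kane \cite{Kane}. The broadest earlier result is due to Smith \cite[Theorem 2.14]{SmiII}. It concerns the twists which he calls favoured, essentially those with $g_A(d)=0$. It requires an alternating structure, and it excludes cofavoured submodules, extra automorphisms of $A[2]$ and universal Selmer elements. Smith raises there the problem of what happens without these conditions. Further cases have since been treated, namely elliptic curves over $\QQ$ by Pan--Tian \cite{PT} and Smith \cite{Smi25}, and certain abelian varieties over $\QQ$ with full $2$-torsion by Bartel--Morgan \cite{BM25,BM26}. Several different laws occur in these works.

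For general $A$, Smith showed that $2^{e_A(d)}$ has bounded moments \cite[Theorem 2.6]{SmiII}; see also Koymans--Smith \cite{KS}. That the distribution converges appears to be new, even for some elliptic curves over number fields, such as the exceptions found in \cite[\S3.1]{SmiII}.

\begin{remark}
The functions $t_B$ obey a joint Erd\H{o}s--Kac law (Proposition \ref{prop:EK}). So at the scale $\sqrt{\log\log X}$, where $X$ bounds the discriminant, the Selmer rank is distributed as a maximum of correlated Gaussians. This coarse statement, of which the normal law of \cite{MP} is an instance, already follows from Smith's bound. Theorem \ref{intro:law} describes the Selmer rank at scale $1$.
\end{remark}

\subsection{Twists after a Galois extension}

Our method also sees the Galois action on Selmer groups.

\begin{theorem}\label{intro:galois}
Let $A/F$ be an abelian variety, let $K/F$ be a finite Galois extension with group $G$, and let $Y$ be a finite $\F_2[G]$-module. Then the set of $d$ for which $\Sel^2(A_d/K)\cong Y$ has a natural density. In particular, for every $r\geq0$, the set of $d$ with $\dim\Sel^2(A_d/F)=r$ has a natural density.
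\end{theorem}

\subsection{Exact formulae and independence}

Given finitely many abelian varieties, we will choose a finite set of places $\Sigma$ and a finite Galois extension $L'/F$. The \emph{type} of a typical twist $d$ then consists of the following data, which take finitely many values:
\begin{itemize}
\item the class of $d$ in $F_v^\times/F_v^{\times2}$ for each $v\in\Sigma$;
\item for each Frobenius class of $L'/F$, the number modulo $8$ of primes $p\notin\Sigma$ in that class which ramify in $F(\sqrt d)$;
\item for each of the abelian varieties, the relative order of the numbers $t_B(d)$.
\end{itemize}

\begin{theorem}\label{intro:exact}
Suppose that for $100\%$ of $d$ the maximum defining $g_A(d)$ is attained by only one submodule $B$. Then for $100\%$ of $d$, the integer $e_A(d)$ depends only on the type of $d$.
\end{theorem}

The local formula of \cite{MP} has this shape, and there the constant is evaluated. That paper also shows that $\Sel^2(E_d/\QQ)$ and $\Sel^2(E_{d\theta}/\QQ)$ almost always meet trivially. We compare the dimensions of such groups.

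\begin{theorem}\label{intro:indep}
Let $\theta\in F^\times$ satisfy $\sqrt\theta\notin F(A[4],\sqrt{-1})$. Among the $d$ of any given type of positive density, $e_A(d)$ and $e_{A_\theta}(d)$ are asymptotically independent.
\end{theorem}

Both statements are cases of a single independence criterion, Theorem \ref{thm:main}(ii).

\begin{remark}
We characterise the limit laws by the averages in Theorem \ref{thm:gauss}, and do not give them in closed form. We obtain no rate of convergence, and we do not treat $2^k$-Selmer groups for $k>1$.
\end{remark}

\subsection{Overview of the proofs}

The difficulty is that the moments of $|\Sel^2|$ grow too quickly to determine its distribution. Already for the Poonen--Rains law, the even and odd parts have the same moments (see \cite{Ell}). Earlier work resolves this with a parity theorem, which is not available for a general subquotient of $A[2]$. We proceed in three steps.

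First, the logarithm of the Tamagawa ratio behaves like the degree of a vector bundle. A Harder--Narasimhan argument shows that $e_A$ is bounded in terms of the Selmer ranks of certain simple pieces of $A[2]$. Each piece has a finite field $\F_q$ of endomorphisms, and moments of size at most about $q^{m^2/2}$.

Second, if a simple piece is self-dual then its Selmer rank is, up to a bounded error, the corank $\rho$ of a symmetric or Hermitian form over $\F_q$. A symmetric form over $\F_q$ is Hermitian over $\F_{q^2}$, and its normalised Gauss sum is then $(-q)^\rho$, up to a known sign. These signed moments supply the missing information, with no need to decide whether the parity of $\rho$ is constrained.

Third, we average all the Gauss sums that arise at once. The answer is a sum over Lagrangian submodules. This step uses the linked variables of Heath-Brown \cite{HB}, and the description of unlinked sets by isotropic subspaces found in Fouvry--Kl\"uners \cite{FK} and Bartel--Morgan \cite{BM25}. The use of grids and of residue symbols between primes for general Galois modules is due to Smith \cite{SmiI,SmiII}, and our submodules of degree zero extend his cofavoured submodules. We prove what we need of these ideas, assuming only duality, reciprocity and classical analytic estimates.

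\subsection{Layout of the paper}

After fixing notation in \S2, we sort primes and twists into classes in \S3. In \S4 we study the local conditions at ramified primes. In \S5 we state the main technical result, Theorem \ref{thm:main}, and deduce the theorems above. In \S6 we write Selmer groups in terms of Gauss sums. Theorem \ref{thm:main} is proved in \S7, granted a formula for the averages of these sums which is proved in \S8.

\section{Notation and conventions}

\subsection{Fields and modules}
We fix a finite Galois extension $L/F$, with group $\Gamma$, containing $\sqrt{-1}$ and the $4$-torsion fields of the abelian varieties under consideration. We fix a finite set $\Sigma$ of places of $F$ containing the archimedean places, those above $2$, those of bad reduction and those ramified in $L$. We take $\Sigma$ so large that the ring $\mathcal O_{E,\Sigma}$ of $\Sigma$-integers is principal for every field $F\subseteq E\subseteq L$. The letters $p,p'$ denote primes of $F$ outside $\Sigma$, and $\Nm$ is the absolute norm.

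A \emph{module} is a finite $\F_2[\Gamma]$-module. We write $M^*=\Hom(M,\F_2)$, and $M^\sigma$, $M_\sigma$ for the invariants and coinvariants of $\sigma\in\Gamma$. Dimensions are over $\F_2$ unless indicated. The character attached to $\sqrt x$ is $\chi_x$. Such characters, quadratic residue symbols and Hilbert symbols take values in $\F_2$.

\subsection{Character sums}
Let $E$ be a number field of degree at most $D$, and let $\psi$ be a non-trivial ray class character of $E$ to a modulus $\mathfrak f$. We use a weak form of Landau's P\'olya--Vinogradov inequality \cite{Lan},
\begin{equation}\label{eq:landau}
\sum_{\Nm\fa\le x}\psi(\fa)\ll_E \Nm(\mathfrak f)\,x^{1-1/D},
\end{equation}
and the Siegel--Walfisz theorem \cite{Mit,Gol}: for each $B>0$, if $\Nm\mathfrak f\le(\log x)^B$ then
\begin{equation}\label{eq:SW}
\sum_{\Nm\fp\le x}\psi(\fp)\ll_{E,B}x(\log x)^{-B}.
\end{equation}

\section{Quadratic twists and the colours of primes}

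\subsection{Colours}
Let $L'\supseteq L$ be a finite Galois extension of $F$, unramified outside $\Sigma$, to be chosen in Lemma \ref{lem:colour}. Let $\CC$ be a set of representatives for the conjugacy classes of $\Gal(L'/F)$. We call its elements \emph{colours}. For $c\in\CC$, let $\sigma_c$ be its image in $\Gamma$, and put $E_c=L^{\sigma_c}$ and $\Omega_c=\Gamma/\langle\sigma_c\rangle$.

The colour $c(p)$ of $p$ is the representative of its Frobenius class, and $w_c$ is the density of primes of colour $c$. A \emph{marking} of $p$ is a prime $\fP\mid p$ of $L'$ with Frobenius element $c=c(p)$. The prime $\fp=\fP\cap E_c$ has completion $F_p$ and is inert in $L/E_c$. So if $\pi$ generates $\fp$ in $\mathcal O_{E_c,\Sigma}$, then the conjugates $\omega\pi$, for $\omega\in\Omega_c$, generate the distinct primes of $L$ above $p$.

Part (iii) of the next lemma is a version of the fact that spins attached to involutions are governed by congruences \cite{FIMR}, \cite[\S8.1]{MS}.

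\begin{lemma}\label{lem:colour}
One can choose $L'$, and a generator $\pi=\pi_p$ of $\fp$ for each marked prime, so that the following depend only on $c=c(p)$:
\begin{enumerate}
\item the square class of $\pi$ at each place of $E_c$ above $\Sigma$;
\item the value at $\fp$ of each quadratic character of $E_c$ unramified outside $\Sigma$;
\item the symbol $\big(\prod_{(1,\omega)\in\mathcal R}\omega\pi\,\big/\,\fp\big)$, for each symmetric $\Gamma$-stable subset $\mathcal R$ of $\Omega_c\times\Omega_c$ disjoint from the diagonal.
\end{enumerate}
\end{lemma}

\begin{proof}
We first give a local formula for the symbol in (iii). Let $\mathcal E'$ and $\mathcal E$ be the \'etale $F$-algebras corresponding to the ordered and unordered pairs in $\mathcal R$. Then $\mathcal E'=\mathcal E[\sqrt\Delta]$ for a $\Sigma$-unit $\Delta$. The two maps $E_c\to\mathcal E'$ send $\pi$ to coprime conjugate elements $\pi_1,\pi_2$, and our symbol is the Jacobi symbol $(\pi_2/\pi_1)$ in $\mathcal E'$. Put $t=\pi_1+\pi_2$ and $m=\pi_1\pi_2$. These lie in $\mathcal E^\times$, and
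\begin{equation}\label{eq:square}
-4\Delta m=y^2-\Delta t^2,\qquad\text{where }y=\sqrt\Delta\,(\pi_1-\pi_2)\in\mathcal E.
\end{equation}
Consider the Hilbert symbol $(t,-\Delta m)_w$ at a prime $w$ of $\mathcal E$ outside $\Sigma$. If $w\nmid m$ it vanishes: either both entries are units, or $w\mid t$ and $-\Delta m$ is a square by \eqref{eq:square}. If $w\mid m$, then $w$ splits in $\mathcal E'$, exactly one prime $w'$ above it divides $\pi_1$, and the Hilbert symbol is $(\pi_2/w')$. Hilbert reciprocity gives
\[(\pi_2/\pi_1)=\sum_{w\mid\Sigma}(t,-\Delta m)_w.\]
At a real $w$ the term is non-zero precisely when $\pi_1$ and $\pi_2$ are both real and negative. At a finite $w$ above $v\in\Sigma$, the term extends to a locally constant function of $\pi\in(E_c\otimes F_v)^\times$, because by \eqref{eq:square} it vanishes near any point where $t=0$.

Now for each field $F\subseteq E\subseteq L$, use only generators $\pi$ whose valuations above $\Sigma$ lie in a fixed finite set. This is possible since the class group is finite. These $\pi$ lie in a compact set at the finite places above $\Sigma$. Hence there is a modulus $\mathfrak m$ of $E$, supported on $\Sigma$ and containing the real places, such that multiplying $\pi$ by an element $\equiv1\bmod^*\mathfrak m$ changes neither (i) nor the terms above. Choose the generators of primes in the same ray class to differ by such elements. Take $L'$ to be the Galois closure of the compositum of the ray class fields. Then the colour determines the ray class of $\fp$, which gives (i) and (iii). The characters in (ii) have conductor dividing $\mathfrak m$, as elements $\equiv1\bmod^*\mathfrak m$ are local squares above $\Sigma$.
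\end{proof}

\subsection{The distribution of colours}
Put $\varpi_p=\Nm_{E_c/F}\pi_p$, a generator of $p$. A $\Sigma$-unit which is a square at all places of $\Sigma$ is a square, since $\mathcal O_{F,\Sigma}$ is principal. So the square class of $\varpi_p$ does not depend on the marking. Each twist is thus uniquely
\[d=u\prod_{p\mid\fd}\varpi_p,\qquad u\in\mathcal O_{F,\Sigma}^\times/\mathcal O_{F,\Sigma}^{\times2},\]
with $\fd$ squarefree and prime to $\Sigma$. Write $n=(n_c)_{c\in\CC}$, where $n_c$ counts the primes of colour $c$ dividing $\fd$. Given $n\bmod2$, the class $u$ and the square classes of $d$ at $\Sigma$ determine one another. A \emph{marked twist} is a twist with a marking of each $p\mid\fd$. Throughout, $\ell=\log\log X$.

\begin{proposition}\label{prop:EK}
Choose $\fd$ uniformly subject to $\Nm\fd\le X$, and put $\nu_c=(n_c-w_c\ell)/\sqrt\ell$. As $X\to\infty$, the variables $n\bmod8$ and $\nu_c$ $(c\in\CC)$ converge jointly to independent variables. The first is uniform on $(\ZZ/8\ZZ)^\CC$, and $\nu_c$ is centred normal of variance $w_c$.
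\end{proposition}

\begin{proof}
For complex numbers $\lambda_c$ of modulus $1$, the function $m\mapsto\sum_{\Nm\fd=m}\prod_c\lambda_c^{n_c}$ is multiplicative and divisor bounded. By the Chebotarev density theorem its mean on primes is $\sum_c w_c\lambda_c$, with an error saving any power of the logarithm. The Selberg--Delange method \cite[Theorem 1]{GK} gives, uniformly in $\lambda$,
\[\EE\prod_c\lambda_c^{n_c}=\kappa(\lambda)(\log X)^{\sum_cw_c(\lambda_c-1)}+o(1),\]
with $\kappa$ continuous and $\kappa(1)=1$. Take $\lambda_c=\zeta_ce^{it_c/\sqrt\ell}$ with $\zeta_c^8=1$. Then $\EE\prod_c\zeta_c^{n_c}e^{it_c\nu_c}$ tends to $\exp(-\sum_cw_ct_c^2/2)$ if all $\zeta_c=1$, and to $0$ otherwise. Now apply L\'evy's continuity theorem.
\end{proof}

\subsection{Grids}
Let $\eta=\eta(X)\le\log\ell$ tend to infinity so slowly that the following two statements hold. This is possible by \eqref{eq:SW} and Proposition \ref{prop:EK}.
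\begin{itemize}
\item If $\psi$ is a non-trivial ray class character of a subfield of $L'$, to a modulus of norm at most $(\log X)^{\eta^3}$, then
\begin{equation}\label{eq:SW2}
\Big|\sum_{\Nm\fp\le x}\psi(\fp)\Big|\le x(\log X)^{-\eta}\qquad\text{for }\log x\ge(\log X)^{1/\eta}.
\end{equation}
\item With probability $1-o(1)$ the vector $n$ is \emph{separated}, meaning that $|f(n)|\ge\eta$ for every non-zero linear form $f$ with integer coefficients in $[-\eta,\eta]$.
\end{itemize}

Call $p$ \emph{tiny} if $\Nm p\le(\log X)^\eta$. Divide the larger norms into intervals $(P/(1+\ell^{-2}),P]$. A \emph{cell} is the set of all marked primes with a given colour and with norm in a given interval. The cell and its primes are \emph{huge} if the interval lies above $\exp((\log X)^{1/\eta})$.

\begin{defi}
A \emph{grid} is the set of marked twists obtained by fixing $u$, fixing the tiny primes and their markings, and choosing one further prime from each of a list of cells lying in distinct intervals. The vector $n$ is constant on a grid. The grid is \emph{good} if:
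\begin{enumerate}
\item $n$ is separated, and $w_c\ell/2\le n_c\le2w_c\ell$ for all $c$;
\item the product of the tiny primes has norm at most $(\log X)^{\eta^2}$;
\item at most $\ell/\sqrt\eta$ of the primes are not huge;
\item each of its cells has at least $P(\log X)^{-3}$ elements, $P$ being the endpoint of the interval.
\end{enumerate}
\end{defi}

\begin{lemma}\label{lem:grids}
Up to a set of size $o(X)$, the set of twists with $\Nm\fd\le X$ is a disjoint union of images of good grids. The uniform measure on a grid induces the uniform measure on its image.
\end{lemma}

\begin{proof}
The second claim holds as primes of the same colour have equally many markings. For the first, fix one marking of each tiny prime. A given ideal $\fa$ divides $\fd$ with probability $O(1/\Nm\fa)$. So two non-tiny primes dividing $\fd$ share an interval with probability $O(1/\ell)$, and outside this event $d$ lies in the image of a unique grid. Condition (i) holds with probability $1-o(1)$. By Markov's inequality, (ii) and (iii) fail with probability $O(1/\eta)$ and $O(1/\sqrt\eta)$. There are $O(\ell^2\log X)$ cells, so (iv) fails with probability $O(\ell^2(\log X)^{-2})$. Finally, $\Nm\fd$ varies on a good grid by a factor of at most $(1+\ell^{-2})^{2\ell}=1+o(1)$, so the grids which cross the boundary $\Nm\fd=X$ account for $o(X)$ twists.
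\end{proof}

\section{Selmer structures along a twist family}

\subsection{Local conditions}
For a module $M$, put $\cH_c(M)=M^{\sigma_c}\oplus M_{\sigma_c}$. Let $p\mid\fd$ be a marked prime of colour $c$. We identify $\cH_c(M)$ with $H^1(F_p,M)$, sending $(x,a)$ to the sum of $\chi_d\cup x$ and the unramified class with value $a$ at Frobenius. This is functorial in $M$. The local Tate pairing between $\cH_c(M)$ and $\cH_c(M^*)$ becomes
\[\langle(x,a),(y,a')\rangle=y(a)+a'(x)+\chi_{-1}(\sigma_c)\,y(x),\]
and so depends only on $c$.

\begin{defi}
A \emph{structure} is a module $M$ with subspaces $\cL_c(M)\subseteq\cH_c(M)$ for $c\in\CC$, such that $\cL_1(M)=M\oplus0$ for the identity colour. A \emph{morphism} is a module homomorphism respecting these subspaces. Submodules, quotients and duals are given structures by taking preimages, images and orthogonal complements respectively. Put
\[\deg_cM=\dim\cL_c(M)-\dim M^{\sigma_c},\qquad \deg M=\sum_cn_c\deg_cM.\]
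\end{defi}

For a submodule $N\subseteq M$ and $\sigma=\sigma_c$, the long exact sequence in cohomology gives an exact sequence
\[0\to N^\sigma\to M^\sigma\to(M/N)^\sigma\to\cL_c(N)\to\cL_c(M)\to\cL_c(M/N)\to0.\]
So $\deg_cM=\deg_cN+\deg_cM/N$. Also $\deg_cM^*=-\deg_cM$, and $(M/N)^*$ is the substructure $N^\perp$ of $M^*$. A bijective morphism cannot decrease any $\deg_c$, and it is an isomorphism exactly when it preserves all of them. In particular, the two natural structures on a subquotient agree.

\begin{lemma}\label{lem:kummer}
For an abelian variety $A$, the subspaces
\[\cL_c=\{(x,(\sigma_c-1)\tilde x)~:~x\in A[2]^{\sigma_c},~2\tilde x=x\}\]
make $A[2]$ a structure. For $p\mid\fd$ of colour $c$, the Kummer image of $A_d(F_p)$ is $\cL_c$, and for each submodule $B$ we have $\deg_cB=\dim(A/B)(F_p)[2]-\dim A(F_p)[2]$.
\end{lemma}

\begin{proof}
Inertia at $p$ acts on $A_d[2^\infty]$ through $\pm1$, non-trivially. So the $2$-primary torsion of $A_d(F_p)$ is $A(F_p)[2]$, and as $p$ is odd this maps isomorphically onto $A_d(F_p)/2A_d(F_p)$. The Kummer cocycle of such a point $x$ is $\tau\mapsto(\tau-1)\tilde x+\chi_d(\tau)x$. This gives the first two claims. The preimage of $\cL_c$ in $H^1(F_p,B)$ is the cokernel of $A_d(F_p)\to(A/B)_d(F_p)$, whose kernel is $B^{\sigma_c}$. Both may be computed on $2$-primary torsion, which gives the last claim.
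\end{proof}

\subsection{The core}
Fix $n$ with all $n_c>0$. Put $g_M=\max_{N\subseteq M}\deg N$, and call the submodules attaining this maximum \emph{optimal}. Call $M$ \emph{balanced} if $g_M=\deg M=0$.

\begin{lemma}\label{lem:core}
\begin{enumerate}
\item There is a least optimal submodule $M_-$ and a greatest one $M_+$. The \emph{core} $M^\circ=M_+/M_-$ is balanced, and its submodules of degree $0$ correspond to the optimal submodules of $M$. Both $M_-$ and $M/M_+$ have zero core.
\item We have $g_{M\oplus M'}=g_M+g_{M'}$ and $g_{M^*}=g_M-\deg M$. Taking cores commutes with direct sums and duals.
\item The balanced structures form an abelian category of finite length, in which the subobjects are the submodules of degree $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i): The bijective morphism $N/(N\cap N')\to(N+N')/N'$ gives
\[\deg N+\deg N'\le\deg(N\cap N')+\deg(N+N').\]
So optimal submodules are closed under sums and intersections. The rest follows from additivity of the degree.

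(ii): For $N\subseteq M\oplus M'$ we similarly have $\deg N\le\deg(N\cap M)+\deg\mathrm{pr}_{M'}(N)$, and likewise with $M$ and $M'$ exchanged. Hence $g$ is additive, and an optimal $N$ lies between $M_-\oplus M'_-$ and $M_+\oplus M'_+$. For duals, use $\deg N^\perp=\deg N-\deg M$.

(iii): For a morphism $f\colon M\to M'$ of balanced structures we have
\[0\le-\deg\ker f=\deg(M/\ker f)\le\deg f(M)\le0.\]
So the kernel, image and cokernel are balanced. As all $n_c>0$, the map $M/\ker f\to f(M)$ is an isomorphism.
\end{proof}

The \emph{constituents} of $M$ are $M_-$, $M/M_+$ and the simple factors of $M^\circ$. They are the graded pieces of a filtration of $M$, and $g_M$ is the sum of $g_W$ over the constituents $W$.

\begin{defi}
Let $M_1,\dots,M_l$ be structures. For submodules $N,N'$ of the same $M_j$, view $\deg N-\deg N'$ as a linear form in $n$. A \emph{chamber} is a component of the complement in $\mathbb R_{>0}^\CC$ of the hyperplanes cut out by the non-zero forms of this kind.
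\end{defi}

\begin{remark}\label{rem:chamber}
The constituents of the $M_j$ are constant on a chamber, and the simple factors of the cores have all $\deg_c=0$. Let $Z$ be a direct sum of copies of the $M_j$, their constituents and the duals of these. By the Jordan--H\"older theorem, every subobject of $Z^\circ$ has all $\deg_c=0$. Hence the set of optimal submodules of $Z$ is also constant on the chamber.
\end{remark}

\section{Main results}

\begin{defi}\label{def:stat}
A \emph{Selmer statistic} is a function
\[h(d)=\dim\Hom_R\big(Y,\Sel^2(A_d/F)\big),\]
where $R$ is a ring acting on an abelian variety $A/F$, and $Y$ is a finite $R/2R$-module. Its \emph{associated structure} is the submodule $M=\Hom_R(Y,A[2])$ of $\Hom(Y,A[2])\cong A[2]^{\dim Y}$.
\end{defi}

Taking $R=\ZZ$ and $Y=\F_2$ gives the Selmer rank. Fix Selmer statistics $h_1,\dots,h_l$ with associated structures $M_1,\dots,M_l$, and put $e_j=h_j-g_{M_j}$. The \emph{type} of a twist, or of a grid, consists of $u$, $n\bmod8$ and the chamber containing $n$. For large $X$ every good grid has a type. The following is proved in \S7.

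\begin{theorem}\label{thm:main}
Fix a type which is taken by good grids for arbitrarily large $X$.
\begin{enumerate}
\item There is a probability measure $\mu$ on $\ZZ^l$ such that, along every sequence of good grids of this type with $X\to\infty$, the law of $(e_1,\dots,e_l)$ converges to $\mu$.
\item Let $J,J'\subseteq\{1,\dots,l\}$. Suppose that no simple factor of a core $M_j^\circ$ with $j\in J$ is isomorphic or dual to a simple factor of a core $M_{j'}^\circ$ with $j'\in J'$. Then $(e_j)_{j\in J}$ and $(e_j)_{j\in J'}$ are independent under $\mu$. In particular, if $M_j^\circ=0$ then $e_j$ is constant under $\mu$.
\end{enumerate}
\end{theorem}

The last assertion is the case $J=J'=\{j\}$.

\begin{cor}\label{cor:main}
The twists of each type have a natural density, and these densities sum to $1$. On a type of positive density, $(e_1,\dots,e_l)$ has limiting distribution $\mu$.
\end{cor}

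\begin{proof}
First order twists by $\Nm\fd$. Let $f$ be a non-zero linear form. If $f(w)\ne0$, then $f(n)$ has the sign of $f(w)$ with probability $1-o(1)$. Otherwise it has the sign of $f(\nu)$. So the first claim follows from Proposition \ref{prop:EK}, and the second from Lemma \ref{lem:grids} and Theorem \ref{thm:main}. A type determines the square classes of $d$ at $\Sigma$. So on each type the norm of the discriminant is a constant multiple of $\Nm\fd$, as is $|d|$ when $F=\QQ$. Changing the ordering therefore only reweights the types.
\end{proof}

\subsection{Statistical results for Selmer ranks}

\begin{proof}[Proof of Theorem \ref{intro:law}]
By Lemma \ref{lem:kummer}, $t_B(d)-\deg B$ depends only on the square classes of $d$ at $\Sigma$. Since $n$ is almost always separated, the relative order of the $t_B(d)$ almost always determines the chamber, and conversely. So the two definitions of type agree outside a set of density zero, and there $g_A(d)-g_{A[2]}$ depends only on the type. Now sum Corollary \ref{cor:main} over types.
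\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:exact}]
Two submodules which are optimal on a chamber have the same $\deg_c$ for all $c$. They then have the same function $t_B$, because each term of $t_B$ depends only on a Frobenius class in $F(A[4])/F$. So on each type of positive density the hypothesis forces $A[2]^\circ=0$, and Theorem \ref{thm:main}(ii) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:indep}]
Choose a colour $c$ which fixes $A[4]$ and $\sqrt{-1}$ but not $\sqrt\theta$. By Lemma \ref{lem:kummer}, $\cL_c(A[2])=\{(x,0)\}$ and $\cL_c(A_\theta[2])=\{(x,x)\}$. Both descriptions pass to subquotients and duals. So no non-zero subquotient of $A[2]$ is isomorphic or dual to one of $A_\theta[2]$, and Theorem \ref{thm:main}(ii) applies.
\end{proof}

\subsection{Statistical results for Galois modules}

\begin{proof}[Proof of Theorem \ref{intro:galois}]
The group $G$ acts on $A'=\mathrm{Res}_{K/F}A$, and Shapiro's lemma identifies the $G$-modules $\Sel^2(A_d/K)$ and $\Sel^2(A'_d/F)$. A finite $\F_2[G]$-module $S$ is isomorphic to $Y$ if and only if $\dim\Hom_G(Y',S)=\dim\Hom_G(Y',Y)$ for $Y'=\F_2[G]$ and for every quotient $Y'$ of $Y$. Indeed, these numbers determine $|S|$ and, by M\"obius inversion, the number of injections $Y\to S$. So the condition in the theorem prescribes the values of finitely many Selmer statistics $h_j=g_{M_j}+e_j$. On each type of positive density, $g_{M_j}$ either vanishes identically or tends to infinity in probability. The result follows from Corollary \ref{cor:main}.
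\end{proof}

\section{Explicit Selmer conditions and Gauss sums}

\subsection{A pairing}
Fix a marked twist, and write $\sigma_p=\sigma_{c(p)}$. For a structure $M$ and $x=(x_p)\in\bigoplus_{p\mid\fd}M^{\sigma_p}$, put
\[\phi_x=\sum_{p\mid\fd}\mathrm{cor}_{E_{c(p)}/F}(\chi_{\pi_p}\cup x_p)\in H^1(F,M),\qquad\varsigma(x)=\Big(\sum_{c(p)=c}x_p\Big)_{c\in\CC}.\]
The class $\phi_x$ is unramified outside $\Sigma$ and $\fd$. Its restriction at $p\mid\fd$ has the form $(x_p,a_p(x))$, where $a_p$ is linear and functorial in $M$. Every class unramified outside $\Sigma$ and $\fd$ is therefore uniquely $\phi_0+\phi_x$, with $\phi_0$ in the finite group $H^1_\Sigma(M)$ of classes unramified outside $\Sigma$. By Lemma \ref{lem:colour}, the restrictions of $\phi_x$ at $\Sigma$ depend only on $\varsigma(x)$, and the value of $\phi_0$ in $M_{\sigma_p}$ depends only on $c(p)$.

Let $U_c(M)\subseteq M^{\sigma_c}$ be the projection of $\cL_c(M)$. For $x\in U_c(M)$, write $\partial x$ for any element with $(x,\partial x)\in\cL_c(M)$. It is well defined modulo $\cL_c(M)\cap M_{\sigma_c}$, which is the annihilator of $U_c(M^*)$. Put $V(M)=\bigoplus_{p\mid\fd}U_{c(p)}(M)$, and define
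\[H_M\colon V(M)\times V(M^*)\to\F_2,\qquad H_M(x,y)=\sum_{p\mid\fd}y_p\big(a_p(x)+\partial x_p\big).\]
The left kernel of $H_M$ is
\[S(M)=\{x~:~\phi_x\text{ lies in }\cL_{c(p)}(M)\text{ at every }p\mid\fd\}.\]

\begin{lemma}\label{lem:pairing}
\begin{enumerate}
\item We have $\dim V(M)-\dim V(M^*)=\deg M$, and
\[0\le\dim S(M)-g_M\le\sum_W(\dim S(W)-g_W),\]
where $W$ runs over the constituents of $M$.
\item The sum $H_M(x,y)+H_{M^*}(y,x)$ is a bilinear function of $\varsigma(x)$ and $\varsigma(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i): If $\cL_c(M)\cap M_{\sigma_c}$ has dimension $i$, then $\dim U_c(M)=\dim\cL_c(M)-i$ and $\dim U_c(M^*)=\dim M^{\sigma_c}-i$. This gives the equality, and hence $\dim S(M)\ge\deg M$. For $N\subseteq M$ the sequence $0\to S(N)\to S(M)\to S(M/N)$ is exact, and both inequalities follow.

(ii): At $p\mid\fd$, write $\phi_x=(x_p,\partial x_p)+(0,a_p(x)+\partial x_p)$, and similarly for $\phi_y$. The two first terms pair to zero, as do the two second terms. So the sum in question is $\sum_{p\mid\fd}\langle\phi_x,\phi_y\rangle_p$. By reciprocity this equals $\sum_{v\in\Sigma}\langle\phi_x,\phi_y\rangle_v$.
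\end{proof}

We identify a morphism $b\colon Z\to Z^*$ with the bilinear form $b(z,z')=(bz')(z)$, so that $b^*$ is its transpose. Put $H_b(z,z')=H_Z(z,bz')$. Part (ii) and functoriality show that
\begin{equation}\label{eq:recip}
H_b(z',z)+H_{b^*}(z,z')\text{ is a bilinear function of }\varsigma(z)\text{ and }\varsigma(z').
\end{equation}

\subsection{Gauss sums}

\begin{defi}
A \emph{quadratic structure} is a structure $Z$ with a morphism $b\colon Z\to Z^*$ such that $s=b+b^*$ is an isomorphism. Put $Q(z)=b(z,z)$. A subspace $N$ is \emph{singular} if $Q(N)=0$, and \emph{Lagrangian} if also $\dim N=\frac12\dim Z$.

Choose elements $z_c^0\in Z^{\sigma_c}$ and linear forms $\xi_c$ on $U_c=U_c(Z)$. A \emph{labelling} is a tuple $z=(z_p)_{p\mid\fd}$ with $z_p=z^0_{c(p)}+y_p$ and $y_p\in U_{c(p)}$. Its \emph{phase} is
\[\Phi(z)=\sum_{p\mid\fd}\big(b(a_p(z),z_p)+b(\partial y_p,y_p)+\xi_{c(p)}(y_p)\big).\]
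The \emph{Gauss sum} attached to $(Z,b,z^0,\xi)$ is the function of marked twists
\[\cG=2^{-g_Z/2}\,|V(Z)|^{-1/2}\sum_z(-1)^{\Phi(z)}.\]
\end{defi}

By Lemma \ref{lem:core}(ii), a product of Gauss sums is the Gauss sum of the orthogonal direct sum. For any $M$ we have the \emph{hyperbolic} structure $Z=M\oplus M^*$, with $b((x,y),(x',y'))=y'(x)$. Here $g_Z=2g_M-\deg M$. If $z^0=0$ and $\xi=0$ then the phase is $H_M(x,y)$, so
\begin{equation}\label{eq:hyp}
\cG=2^{-g_M}|S(M)|.
\end{equation}

\begin{lemma}\label{lem:stat}
Let $h$ be a Selmer statistic with associated structure $M$. Then $h=\dim S(M)+O(1)$. If all $n_c>0$, then $2^{h-g_M}$ is a linear combination of Gauss sums for $M\oplus M^*$, with coefficients depending only on $u$ and $n\bmod2$.
\end{lemma}

\begin{proof}
The decomposition $\phi_0+\phi_x$ commutes with $R$. So $2^h$ counts the pairs
\[\phi_0\in\Hom_R(Y,H^1_\Sigma(A[2])),\qquad x\in\bigoplus_{p\mid\fd}M^{\sigma_p},\]
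for which $\phi_0+\phi_x$ satisfies the local conditions for $A_d[2]^{\dim Y}$. Fix $\phi_0$. The condition at $\Sigma$ is a condition on $\varsigma(x)$, depending on $u$ and $n\bmod2$. At the primes of colour $c$, the condition is either impossible or reads $(x_p,a_p(x))\in(x_c^0,a_c^0)+\cL_c(M)$, for some fixed $(x_c^0,a_c^0)$. So the solutions $x$ lie in one coset of $S(M)$. For $\phi_0=0$ they include all $x\in S(M)$ with $\varsigma(x)=0$. This proves the first claim.

The condition at $p$ says that $x_p-x_c^0\in U_c(M)$, and that $a_p(x)+a_c^0+\partial(x_p-x_c^0)$ is killed by all $y_p\in U_c(M^*)$. Detect the latter by averaging over $y_p$, and expand the condition on $\varsigma(x)$ in characters. This gives the second claim.
\end{proof}

Let $\cN$ be a $\Gamma$-stable coset of a Lagrangian submodule $N$. Put
\[\tau_\cN=2^{-(\deg N)/2}\,|V(Z)|^{-1/2}\sum_{z\,:\,\text{all }z_p\in\cN}(-1)^{\Phi(z)}.\]
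Our analytic input is the following, which is proved in \S8.

\begin{theorem}\label{thm:gauss}
Fix $(Z,b,z^0,\xi)$.
\begin{enumerate}
\item If all $n_c>0$, then $\tau_\cN$ depends only on $u$ and $n\bmod8$, and $|\tau_\cN|\le|Z|^{|\CC|/2}$.
\item Uniformly over good grids, as $X\to\infty$ the mean of $\cG$ is
\[\EE\,\cG=\sum_\cN\tau_\cN+o(1),\]
where $\cN$ runs over the $\Gamma$-stable cosets of the optimal Lagrangian submodules of $Z$.
\end{enumerate}
\end{theorem}

\section{Proof of Theorem \ref{thm:main}}

Fix a type. In this section, means and limits are taken along an arbitrary sequence of good grids of this type with $X\to\infty$. Call a function \emph{admissible} if it is a fixed linear combination of Gauss sums for structures $Z$ as in Remark \ref{rem:chamber}. Admissible functions form an algebra, which contains each $2^{e_j}$ by Lemma \ref{lem:stat}. By Theorem \ref{thm:gauss} and Remark \ref{rem:chamber}, the mean of an admissible function has a limit, and this limit does not depend on the sequence.

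\subsection{Moments of the constituents}
If $W$ is a simple balanced structure then $k=\End(W)$ is a finite division ring, hence a field. We write $q=|k|$.

\begin{lemma}\label{lem:tails}
Let $W$ be a constituent of some $M_j$. There is a constant $C$ such that, for all $m\ge1$,
\[\lim\EE\big(2^{-g_W}|S(W)|\big)^m\le C^m\cdot\begin{cases}1&\text{if }W^\circ=0,\\ q^{m^2/4}&\text{if $W$ is simple balanced and }W\not\cong W^*,\\ q^{m^2/2}&\text{if $W$ is simple balanced and }W\cong W^*.\end{cases}\]
\end{lemma}

\begin{proof}
By \eqref{eq:hyp} and Theorem \ref{thm:gauss}, it suffices to count the optimal Lagrangian submodules $N$ of $Z=W^m\oplus(W^*)^m$. In the first case $Z^\circ=0$, so there is at most one. In the second, $N$ is the direct sum of a subobject of $W^m$ and its annihilator. These correspond to subspaces of $k^m$, of which there are at most $4(m+1)q^{m^2/4}$.

In the third case $Z\cong W^{2m}$ and $N\cong W^m$. Choose successively the components $f_1,\dots,f_m\colon W\to Z$ of an isomorphism $W^m\to N$. The morphism $f_i$ lands in the orthogonal complement of the earlier images, which is isomorphic to $W^{2m-i+1}$. So there are at most $\prod_{i=1}^mq^{2m-i+1}$ tuples. Each $N$ arises from $|\mathrm{GL}_m(k)|\ge q^{m^2}/4$ of them, so there are at most $4q^{m(m+1)/2}$ possibilities for $N$.
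\end{proof}

\subsection{Signed moments}

\begin{proposition}\label{prop:signed}
Let $W\cong W^*$ be a simple balanced constituent. There is a function $\rho=\dim_kS(W)+O(1)$, with values in $\ZZ_{\ge0}$, such that either $(-\sqrt q)^\rho$ is admissible, or both $q^\rho$ and $(-q)^\rho$ are admissible.
\end{proposition}

\begin{proof}
Let $f\colon W\to W^*$ be an isomorphism. Either $f=f^*$, or $f+f^*$ is non-zero and hence an isomorphism. So there is a symmetric isomorphism $s\colon W\to W^*$. Let $\alpha\mapsto\bar\alpha$ be the adjoint involution which it induces on $k$. Let $V^0$ be the kernel of $\varsigma$ on $V(W)$, a $k$-subspace of fixed codimension. By \eqref{eq:recip}, $H_s$ is symmetric on $V^0$. By functoriality, $H_s(\alpha z,z')=H_s(z,\bar\alpha z')$. Let $\rho$ be the $k$-dimension of the radical of $H_s$ on $V^0$. Since the left kernel of $H_s$ on $V(W)$ is $S(W)$, we have $\rho=\dim_kS(W)+O(1)$.

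Suppose first that the involution is non-trivial, with fixed field $k_0$ of order $\sqrt q$. Then on $V^0$ we have $H_s=\Tr_{k/\F_2}\circ\,\mathsf h$, for a Hermitian form $\mathsf h$ of corank $\rho$. Choose $\beta\in k$ with $\beta+\bar\beta=1$, and put $b(z,z')=s(\beta z,z')$. Then $b+b^*=s$, so $(W,b)$ is a quadratic structure. With $z^0=0$ and $\xi=0$, its phase on $V^0$ is
\[H_b(z,z)=\Tr_{k_0/\F_2}\mathsf h(z,z).\]
Diagonalise $\mathsf h$. The norm $k^\times\to k_0^\times$ is onto, with fibres of size $\sqrt q+1$. So a non-zero diagonal entry contributes a factor $1-(\sqrt q+1)=-\sqrt q$ to the exponential sum, while a zero entry contributes $q$. Hence
\[|V^0|^{-1/2}\sum_{z\in V^0}(-1)^{H_b(z,z)}=(-1)^{\dim_kV^0}(-\sqrt q)^\rho.\]
The left side is admissible, as one sees by detecting $\varsigma(z)=0$ with the forms $\xi_c$. The parity of $\dim_kV^0$ is fixed by $n\bmod2$. So $(-\sqrt q)^\rho$ is admissible.

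Now suppose that the involution is trivial. Then
\[q^\rho=|V^0|^{-1}\sum_{z,z'\in V^0}(-1)^{H_s(z,z')}\]
is admissible, being a combination of Gauss sums for $W\oplus W^*$. Let $k'/k$ be the quadratic extension. Give $W'=W\otimes_kk'\cong W^2$ the symmetric isomorphism
\[s'(z\otimes\alpha,z'\otimes\alpha')=s\big(\Tr_{k'/k}(\alpha\bar\alpha')z,z'\big),\]
where the bar now denotes conjugation over $k$. This conjugation is the adjoint involution of $s'$ on $k'$. The radical of $H_{s'}$ on $V^0\otimes_kk'$ has $k'$-dimension $\rho$. The previous computation, applied to $(W',s',k')$, shows that $(-q)^\rho$ is admissible.
\end{proof}

\subsection{A determinate moment problem}
Entire functions were used for related moment problems by Heath-Brown \cite{HB} and Wood \cite{Wood}. With the signed moments available, Jensen's formula is enough.

\begin{lemma}\label{lem:jensen}
Let $\mu,\mu'$ be probability measures on $\ZZ_{\ge0}^r\times\ZZ^l$, with coordinates $(\rho,e)$, both supported where $|e|\le C(1+|\rho|)$. Suppose that for each $i\le r$ there are $\alpha_i\ge0$ and $\Lambda_i\subseteq\mathbb R^\times$ such that, as $T\to\infty$, both measures satisfy
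\[\log\int T^{\rho_i}\le(\alpha_i+o(1))(\log T)^2,\quad\text{while}\quad\liminf\frac{\#\{\lambda\in\Lambda_i:|\lambda|\le T\}}{\log T}>2\alpha_i.\]
If $\mu$ and $\mu'$ give the same integral to $2^{m\cdot e}\prod_i\lambda_i^{\rho_i}$ for all $m\in\ZZ_{\ge0}^l$ and $\lambda_i\in\Lambda_i$, then $\mu=\mu'$.
\end{lemma}

\begin{proof}
Fix $m$. By H\"older's inequality, $f(\lambda)=\int2^{m\cdot e}\prod_i\lambda_i^{\rho_i}\,d(\mu-\mu')$ is entire on $\mathbb C^r$. Fix all variables but $\lambda_i$, and apply H\"older's inequality with an exponent close to $1$ on $|\lambda_i|^{\rho_i}$. This gives $\log|f|\le(\alpha_i+o(1))(\log T)^2$ for $|\lambda_i|\le T$. By Jensen's formula, a non-zero entire function vanishing on $\Lambda_i$ has maximum modulus at least $\exp(\alpha(\log T)^2)$ for some $\alpha>\alpha_i$ and all large $T$. Treating one variable at a time, we find $f=0$.

So for each value of $\rho$, the restriction of $\mu-\mu'$ to that value integrates every $2^{m\cdot e}$ to zero. This restriction has finite support, so it vanishes by polynomial interpolation.
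\end{proof}

\subsection{Completing the argument}
To each constituent $W_i$ of each $M_j$ attach data as follows. In the last row, $\rho_i$ and the choice of $\Lambda_i$ come from Proposition \ref{prop:signed}. Throughout, $m$ runs over positive integers.
\[\begin{array}{l|c|c|c}
W_i&\rho_i&\Lambda_i&\alpha_i\\\hline
\text{zero core}&\dim S(W_i)-g_{W_i}&\{2^m\}&0\\
\text{simple, not self-dual}&\dim_kS(W_i)&\{q^m\}&1/(4\log q)\\
\text{simple, self-dual}&\rho&\{(-\sqrt q)^m\}\text{ or }\{\pm q^m\}&1/(2\log q)
\end{array}\]
The counting functions of the $\Lambda_i$, divided by $\log T$, tend to $1/\log2$, $1/\log q$ and $2/\log q$ respectively. Each limit exceeds $2\alpha_i$. By Lemmas \ref{lem:pairing}(i) and \ref{lem:stat} we have $|e|\le C(1+|\rho|)$. By \eqref{eq:hyp}, Lemma \ref{lem:stat} and Proposition \ref{prop:signed}, all the test functions of Lemma \ref{lem:jensen} are admissible.

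Lemma \ref{lem:tails} shows that the laws of $(\rho,e)$ are tight, that the test functions are uniformly integrable, and that every subsequential limit satisfies the growth hypothesis of Lemma \ref{lem:jensen}. So any two subsequential limits coincide. This proves (i).

For (ii), let $Z$ be built from the $M_j$ with $j\in J$, their constituents and duals, and let $Z'$ be built likewise from $J'$. The cores of $Z$ and $Z'$ have no simple factor in common. So every optimal submodule of $Z\oplus Z'$ is a direct sum of optimal submodules of $Z$ and $Z'$. Since $\tau_{\cN\times\cN'}=\tau_\cN\tau_{\cN'}$, Theorem \ref{thm:gauss} gives
\[\lim\EE\,\cG\cG'=\lim\EE\,\cG\cdot\lim\EE\,\cG'\]
for Gauss sums $\cG$ of $Z$ and $\cG'$ of $Z'$. List the variables $(\rho,e)$ attached to $J$, followed by those attached to $J'$. Lemma \ref{lem:jensen} shows that their joint limit law is the product of the two marginals.\qed

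\section{Proof of Theorem \ref{thm:gauss}}

Implied constants in this section may depend on $(Z,b)$, $L'$ and $\Sigma$.

\subsection{Expressing the phase in terms of residue symbols}
Call $z,z'\in Z$ \emph{linked} if $Q(z+\gamma z')\ne0$ for some $\gamma\in\Gamma$. An element may be linked with itself. In what follows, elements of $\F_2$ used as exponents are read in $\{0,1\}$.

\begin{lemma}\label{lem:symbols}
We can write $\Phi(z)=\sum_p\Phi_p+\sum_{\{p,p'\}}\Phi_{p,p'}$, with the following properties.
\begin{enumerate}
\item The term $\Phi_p$ depends only on $u$, $z_p$ and the marked prime $p$. If $z_p$ is not linked with itself, then $\Phi_p$ depends only on $u$, $z_p$ and $c(p)$.
\item For $p\ne p'$, up to a term depending only on the two colours and the two labels,
\[\Phi_{p,p'}=(\beta/\fp),\qquad\beta=\prod_{\omega\in\Omega_{c(p')}}(\omega\pi_{p'})^{Q(z_p+\omega z_{p'})}\in E_{c(p)}.\]
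If $z_p$ and $z_{p'}$ are not linked then $\beta=1$. Otherwise $\beta$ has odd valuation at some prime above $p'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Only $\sum_pb(a_p(z),z_p)$ needs attention. The element $a_p(z)$ is the value at Frobenius of $\phi_z+\chi_d\cup z_p$. Restrict this class to $E_{c(p)}$ and apply $b(\cdot,z_p)$. Since $d=u\prod_{p'}\prod_\omega\omega\pi_{p'}$, the double coset formula gives
\[b(a_p(z),z_p)=Q(z_p)(u/p)+\sum_{p'\mid\fd}[p',p],\qquad[p',p]=\Big(\prod_{\omega}(\omega\pi_{p'})^{b(z_p+\omega z_{p'},\,z_p)}\Big/\fp\Big).\]
For $p'=p$ the factor with $\omega=1$ has exponent $0$, so the symbol is defined. If $z_p$ is not linked with itself, then $(\omega_1,\omega_2)\mapsto b(\omega_1z_p+\omega_2z_p,\omega_1z_p)$ is symmetric. So (i) follows from Lemma \ref{lem:colour}(ii) and (iii).

For $p\ne p'$ put $\Phi_{p,p'}=[p',p]+[p,p']$. The field factors of $E_{c(p)}\otimes_FE_{c(p')}$ correspond to $\Gamma$-orbits of pairs $(\omega_1,\omega_2)$. Put $v=\omega_1z_p+\omega_2z_{p'}$. Then $[p',p]$ is the sum of the Jacobi symbols $(\pi_{p'}/\pi_p)$ over the factors with $b(v,\omega_1z_p)=1$. Likewise $[p,p']$ is the sum of $(\pi_p/\pi_{p'})$ over those with $b(v,\omega_2z_{p'})=1$. By quadratic reciprocity and Lemma \ref{lem:colour}(i), the two Jacobi symbols in a given factor differ by a function of the colours. The two coefficients sum to $Q(v)$, and (ii) follows.
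\end{proof}

\subsection{Sums over a singular submodule}
Let $\cN$ be a $\Gamma$-stable coset of a singular submodule $N$, and let $J$ be a set of primes dividing $\fd$. A \emph{box} of shape $(J,\cN)$ is a set of labellings obtained by prescribing the labels outside $J$, and letting those in $J$ vary subject to lying in $\cN$.

\begin{lemma}\label{lem:box}
There are integers $\epsilon_c\le\deg_cN$, depending only on $N$, such that the sum of $(-1)^\Phi$ over any box of shape $(J,\cN)$ is either $0$ or has square
\[2^i\prod_{p\in J}2^{\epsilon_{c(p)}}|U_{c(p)}|,\qquad\text{for an integer $i$ with }|i|\le|\CC|\dim Z.\]
If $N$ is Lagrangian then $\epsilon_c=\deg_cN$ for all $c$. Otherwise $\epsilon_1<\deg_1N$.
\end{lemma}

\begin{proof}
A non-empty box is an affine space under $V_N=\bigoplus_{p\in J}(U_{c(p)}\cap N)$. On it, $\Phi$ is a quadratic function with polar form $H_b(z,z')+H_b(z',z)$. So the sum is $0$, or its square is $|V_N|$ times the order of the radical of this form. By \eqref{eq:recip}, the form differs from $H_s$ by a form of rank at most $|\CC|\dim Z$.

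For $z\in V_N$, functoriality shows that $a_p(z)$ lies in the image of $N$. Since $s$ vanishes on $N$, the form $H_s$ is block diagonal on $V_N$:
\[H_s(z,z')=\sum_{p\in J}s(\partial z_p,z'_p).\]
So the formula holds with $\epsilon_c=\dim(U_c\cap N)+\dim\mathrm{rad}_c-\dim U_c$, where $\mathrm{rad}_c$ is the left kernel of $s(\partial z,z')$ on $U_c\cap N$.

It remains to compute $\epsilon_c$. Drop the subscript $c$. Let $I'\subseteq I$ be the images of $N\subseteq N^\perp$ in $Z_\sigma$, and put $\cL_0=\cL\cap Z_\sigma$. Under $s$, the annihilators of $N^\sigma$ and $U$ are $I$ and $\cL_0$. So the annihilator of $U\cap N$ is $\cL_0+I$, and
\[\dim(U\cap N)-\dim U=\dim(\cL_0\cap I)-\dim I.\]
Moreover $\mathrm{rad}$ is the projection of $\cL\cap(N^\sigma\oplus I)$, and this projection has kernel $\cL_0\cap I$. Comparing with the definition of $\cL(N)$ as a preimage, we get
\[\epsilon_c=\dim\big(\cL\cap(N^\sigma\oplus I)\big)-\dim I,\qquad\deg_cN=\dim\big(\cL\cap(N^\sigma\oplus I')\big)-\dim I'.\]
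Hence $\epsilon_c\le\deg_cN$, with equality if $N=N^\perp$. For the identity colour, $\epsilon_1=\dim N-\dim N^\perp$ and $\deg_1N=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gauss}(i)]
By Lemma \ref{lem:box}, $\tau_\cN$ is $0$ or $\pm2^{i/2}$ with $|i|\le|\CC|\dim Z$. This gives the bound, and shows that $\tau_\cN$ takes finitely many values.

Fix $u$. No two elements of $\cN$, equal or not, are linked. So by Lemma \ref{lem:symbols}, the phase of a labelling with values in $\cN$ depends only on the numbers, modulo $4$, of primes with each given colour and label. Expand $(-1)^\Phi$ in characters of these numbers, and sum over the label of each prime separately. For $n$ with positive coordinates this gives
\[\tau_\cN=\sum_j\alpha_j\prod_c\lambda_{j,c}^{n_c},\]
where the $\alpha_j$ are non-zero and the tuples $\lambda_j\in(\QQ(\zeta_8)^\times)^\CC$ are distinct. By independence of characters, each $\prod_c\lambda_{j,c}^{n_c}$ is a fixed linear combination of translates of $n\mapsto\tau_\cN$. It therefore takes finitely many values. So every $\lambda_{j,c}$ is a root of unity in $\QQ(\zeta_8)$, and $\lambda_{j,c}^8=1$.
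\end{proof}

\subsection{Linked labels}
Now fix a good grid. We index the primes dividing $\fd$ by the tiny primes and the cells. The set of labellings is then the same for all members of the grid, and has at most $|Z|^{2\ell}=(\log X)^{O(1)}$ elements. Call a labelling \emph{negligible} if either
\begin{itemize}
\item[(a)] two distinct non-tiny indices have linked labels, or
\item[(b)] some huge index has a label which is not linked with itself, but is linked with the label of a tiny index.
\end{itemize}

\begin{lemma}\label{lem:negligible}
We have $\sum_{z\textup{ negligible}}|\EE(-1)^{\Phi(z)}|=o(1)$.
\end{lemma}

\begin{proof}
Since $\eta\to\infty$, it suffices to bound each term by $O((\log X)^{6-\delta\eta})$ for a fixed $\delta>0$. Put $D=[L':\QQ]$. We view a marked prime of colour $c$ as a prime of the fixed field $E'$ of $c$ in $L'$. In this way we obtain exactly the primes of $E'$ outside $\Sigma$ which have degree $1$ over $F$ and Artin symbol $c$ in the cyclic extension $L'/E'$. The symbols $(\beta/\fp)$ may be computed in $E'$.

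Suppose that (a) holds, for cells with endpoints $P\ge P'$. Fix the primes in all other cells. By Lemma \ref{lem:symbols}, we must bound
\[\mathcal S=\sum_{\fP}\sum_{\fP'}\alpha(\fP)\alpha'(\fP')\psi_{\fP'}(\fP),\]
where $\alpha,\alpha'$ are signs, $\fP$ runs over the cell with endpoint $P$, and $\psi_{\fP'}$ is a quadratic character of $E'$. This character is ramified above $p'$, and unramified outside $p'$ and $\Sigma$. So the product of two of them has modulus of norm $O(P'^{2D})$, and is non-trivial unless they belong to the same $p'$. Put $k=D(2D+1)$. H\"older's inequality gives
\[|\mathcal S|^k\ll P'^{k-1}\sum_{\Nm\fa\le P^k}\Big|\sum_{\fP'}\alpha''(\fP')\psi_{\fP'}(\fa)\Big|\]
for some signs $\alpha''$. By the Cauchy--Schwarz inequality and \eqref{eq:landau}, the right side is
\[\ll P'^{k-1}P^{k/2}\big(P'P^k+P'^{2+2D}P^{k-k/D}\big)^{1/2}\ll P'^{k-1/2}P^k.\]
Dividing $\mathcal S$ by the sizes of the two cells, and using $P'\ge(\log X)^\eta$, we obtain the bound $O((\log X)^{6-\eta/(2k)})$.

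Suppose that (b) holds and (a) does not. Fix all primes except that in the huge cell in question. By Lemma \ref{lem:symbols}, $(-1)^\Phi$ is then a constant sign times $\psi(\fP)$, for a quadratic character $\psi$ of $E'$. This character is ramified above some tiny prime, and its modulus has norm $O((\log X)^{D\eta^2})$. Detect the Artin symbol using the characters of $\Gal(L'/E')$. These are unramified outside $\Sigma$, so their products with $\psi$ remain non-trivial. Primes of degree greater than $1$ contribute $O(\sqrt P)$. So \eqref{eq:SW2} gives the bound $O((\log X)^{3-\eta})$.
\end{proof}

\subsection{The remaining labellings}
For a labelling $z$, let $\Theta$ be the union of the $\Gamma$-orbits of those values which $z$ takes at two or more huge indices. Let $\cN(z)$ be the affine span of $\Theta$. For large $X$ this is a $\Gamma$-stable coset of a submodule $N(z)$.

\begin{lemma}\label{lem:span}
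If $z$ is not negligible then $N(z)$ is singular. If moreover $N(z)$ is Lagrangian, then every label of $z$ lies in $\cN(z)$.
\end{lemma}

\begin{proof}
If $Q(v+v')=0$ for all $v,v'$ in some subset of $Z$, then the affine span of that subset is a coset of a singular subspace. Indeed, the differences from a base point have $Q=0$ and are pairwise orthogonal. Since (a) fails, this applies to $\Theta$. In particular, no element of $\Theta$ is linked with itself.

Let $v$ be the label at any index. Each repeated value occurs at some huge index other than this one. As (a) and (b) fail, $v$ is not linked with any element of $\Theta$. So $\Theta\cup\{v\}$ also spans a coset of a singular subspace. A Lagrangian subspace is maximal among singular ones, which gives the second claim.
\end{proof}

Call a box of shape $(J,\cN)$ \emph{small} if $\cN$ is a coset of a non-Lagrangian submodule and $J$ omits only $O(\ell/\sqrt\eta)$ indices. By Lemma \ref{lem:box}, a small box contributes to $\cG$ at most
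\begin{equation}\label{eq:small}
2^{(\deg N-g_Z-n_1)/2+o(\ell)}\le2^{-w_1\ell/4+o(\ell)}
\end{equation}
in absolute value, at every member of the grid.

\begin{lemma}\label{lem:incl}
Let $\cN$ be a $\Gamma$-stable coset of a singular non-Lagrangian submodule, and let $\mathcal Y$ be a subset of $Z$ containing $\cN$. The indicator function of the set of labellings with values in $\mathcal Y$ and with $\cN(z)=\cN$ is a signed sum of $2^{o(\ell)}$ indicator functions of small boxes.
\end{lemma}

\begin{proof}
For a set $J$ of more than $|Z|$ huge indices, let $\cB(J,\cN)$ be the set of labellings of $J$ with values in $\cN$. Let $\cB^\circ(J,\cN)$ consist of those for which the orbits of the repeated values span $\cN$.

Consider a labelling of $J$ for which the orbits of the repeated values span $\cN'$. It is given uniquely by an assignment of distinct labels outside $\cN'$ to a subset $J_0\subseteq J$, together with an element of $\cB^\circ(J\setminus J_0,\cN')$. Conversely, any such data define a labelling of this kind. Here $|J_0|\le|Z|$, so there are $\ell^{O(1)}$ choices for $J_0$ and its labels.

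Thus $\cB(J,\cN)\setminus\cB^\circ(J,\cN)$ is a disjoint union of $\ell^{O(1)}$ sets, each consisting of prescribed labels on some $J_0$ together with all of $\cB^\circ(J\setminus J_0,\cN')$, for some $\cN'\subsetneq\cN$. By induction on $\dim\cN$, the indicator of $\cB^\circ(J,\cN)$ is a signed sum of $\ell^{O(1)}$ indicators of sets of the following form: $O(1)$ labels are prescribed, and the others range over a coset $\cN'\subseteq\cN$.

Now fix the non-huge labels, in one of at most $|Z|^{\ell/\sqrt\eta}$ ways. Decompose the huge labels as in the second paragraph, with $\cN'=\cN$ and with the labels on $J_0$ required to lie in $\mathcal Y$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gauss}(ii)]
Split the sum defining $\cG$ according to $\cN(z)$. The normalising factor in $\cG$ is at most $1$. So by Lemma \ref{lem:negligible}, any set of negligible labellings contributes $o(1)$ to $\EE\,\cG$. By Lemma \ref{lem:span}, this disposes of the labellings with $N(z)$ not singular. Those with $N(z)$ singular but not Lagrangian contribute $o(1)$, by \eqref{eq:small} and Lemma \ref{lem:incl} with $\mathcal Y=Z$.

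Let $\cN$ be a $\Gamma$-stable coset of a Lagrangian submodule $N$. Among the labellings with $\cN(z)=\cN$, Lemma \ref{lem:span} lets us discard those with a label outside $\cN$. Lemma \ref{lem:incl} with $\mathcal Y=\cN$ lets us add the labellings with values in $\cN$ and with $\cN(z)\subsetneq\cN$. We are left with all labellings with values in $\cN$, and so
\[\EE\,\cG=\sum_\cN2^{(\deg N-g_Z)/2}\,\tau_\cN+o(1).\]
If $N$ is not optimal then $g_Z-\deg N\ge\eta$ for large $X$, because $n$ is separated. The $\tau_\cN$ are bounded, so only the optimal $N$ remain.
\end{proof}

\begin{thebibliography}{FIMR13}

\bibitem[BM25]{BM25} A. Bartel and A. Morgan, \emph{Hasse principle in twist families and distributions of $2$-Selmer groups}, arXiv:2508.14026.

\bibitem[BM26]{BM26} A. Bartel and A. Morgan, \emph{On $2$-Selmer distributions for abelian varieties with extra endomorphisms}, with an appendix by S. Frengley, arXiv:2612.02246.

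\bibitem[Ell26]{Ell} J. S. Ellenberg, \emph{Recent progress around Cohen--Lenstra heuristics}, arXiv:2606.06024.

\bibitem[FK07]{FK} \'E. Fouvry and J. Kl\"uners, \emph{On the $4$-rank of class groups of quadratic number fields}, Invent. Math. \textbf{167} (2007).

\bibitem[FIMR13]{FIMR} J. B. Friedlander, H. Iwaniec, B. Mazur and K. Rubin, \emph{The spin of prime ideals}, Invent. Math. \textbf{193} (2013).

\bibitem[Gol70]{Gol} L. J. Goldstein, \emph{A generalization of the Siegel--Walfisz theorem}, Trans. Amer. Math. Soc. \textbf{149} (1970).

\bibitem[GK19]{GK} A. Granville and D. Koukoulopoulos, \emph{Beyond the LSD method for the partial sums of multiplicative functions}, Ramanujan J. \textbf{49} (2019).

\bibitem[HB94]{HB} D. R. Heath-Brown, \emph{The size of Selmer groups for the congruent number problem, II}, Invent. Math. \textbf{118} (1994).

\bibitem[Kan13]{Kane} D. Kane, \emph{On the ranks of the $2$-Selmer groups of twists of a given elliptic curve}, Algebra Number Theory \textbf{7} (2013).

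\bibitem[KS26]{KS} P. Koymans and A. Smith, \emph{Tamagawa ratios and unbounded Selmer moments}, arXiv:2606.31649.

\bibitem[Lan18]{Lan} E. Landau, \emph{Verallgemeinerung eines P\'olyaschen Satzes auf algebraische Zahlk\"orper}, Nachr. Ges. Wiss. G\"ottingen (1918).

\bibitem[Mit56]{Mit} T. Mitsui, \emph{Generalized prime number theorem}, Jap. J. Math. \textbf{26} (1956).

\bibitem[MP20]{MP} A. Morgan and R. Paterson, \emph{On $2$-Selmer groups of twists after quadratic extension}, arXiv:2011.04374.

\bibitem[MS22]{MS} A. Morgan and A. Smith, \emph{Field change for the Cassels--Tate pairing and applications to class groups}, arXiv:2206.13403.

\bibitem[PT25]{PT} J. Pan and Y. Tian, \emph{On the distribution of $2$-Selmer ranks of quadratic twists of elliptic curves over $\QQ$}, arXiv:2503.21462.

\bibitem[Smi22a]{SmiI} A. Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I}, arXiv:2207.05674.

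\bibitem[Smi22b]{SmiII} A. Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families II}, arXiv:2207.05143.

\bibitem[Smi25]{Smi25} A. Smith, \emph{The Birch and Swinnerton-Dyer conjecture implies Goldfeld's conjecture}, arXiv:2503.17619.

\bibitem[Woo17]{Wood} M. M. Wood, \emph{The distribution of sandpile groups of random graphs}, J. Amer. Math. Soc. \textbf{30} (2017).

\end{thebibliography}

\end{document}
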